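# A Fully Dynamic $n^{o(1)}$-Approximation for Longest Common Subsequence

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Longest Common Subsequence (LCS) of two strings of length at most $n$ that change by insertions, deletions and substitutions. Its exact length can be maintained in time $\widetilde O(n)$ per update, and any polynomial improvement would refute the Strong Exponential Time Hypothesis.

For two related problems, approximation is known to allow much faster updates. Gawrychowski and Janczewski [STOC'21] approximate the longest increasing subsequence with polylogarithmic update time. Kociumaka, Mukherjee and Saha [FOCS'23] approximate edit distance within a factor $n^{o(1)}$ with update time $n^{o(1)}$. No such result has been known for LCS.

We give a randomized algorithm that maintains an $n^{o(1)}$-approximation of the length of the LCS in amortized time $n^{o(1)}$ per update. Both bounds are $2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}$. The algorithm (1) supports edits anywhere in both strings, (2) needs no assumption on the alphabet, the letter frequencies or the length of the LCS, and (3) is correct with high probability against an adaptive adversary.

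## 1 Introduction

The length $L(x,y)$ of a longest common subsequence of strings $x$ and $y$ is a standard measure of their similarity. For strings of length $n$, dynamic programming computes it in time $O(n^2)$ [WF74]. Time $O(n^{2-\delta})$ is impossible for every $\delta>0$ under the Strong Exponential Time Hypothesis (SETH) [ABW15, BK15].

This has motivated fast approximation algorithms. In linear time, Hajiaghayi, Seddighin, Seddighin and Sun [HSSS19] reached ratio $O(n^{0.498})$, and Bringmann, Cohen-Addad and Das [BCD21] reached $\widetilde O(n^{0.4})$. Nosatzki [Nos21] then obtained ratio $\exp(\log n/(\log\log n)^c)$ for a constant $c>0$, using the sublinear-time algorithm of Andoni, Nosatzki, Sinha and Stein [ANSS22] for the longest increasing subsequence (LIS). Recently, Mao and Rubinstein [MR26] gave an approximation scheme running in time $n^2/2^{\log^{\Omega(1)}n}$.

In the *fully dynamic* problem, both strings are edited one letter at a time, and an answer is required after every edit. Charalampopoulos, Kociumaka and Mozes [CKM20] maintain $L(x,y)$ exactly with update time $\widetilde O(n)$, which is essentially optimal under SETH. For LIS, the special case in which no letter repeats within a string, a line of work [MS20, KS21, GJ21] led to a $(1+\varepsilon)$-approximation with polylogarithmic update time. For edit distance, Kociumaka, Mukherjee and Saha [KMS23] made both the ratio and the update time subpolynomial. Is the same possible for LCS?

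The known tools do not answer this question. An approximation of edit distance says little about $L=L(x,y)$ when $L\ll n$. Rerunning a static algorithm whenever its answer may have expired costs $n^{1+o(1)}/L$ per update. The reduction from LCS to LIS [HS77] can turn one edit into $n$ updates. To our knowledge, every previous approach has a polynomial ratio or a polynomial update time.

### 1.1 Our Contribution

We answer the question affirmatively, with a tradeoff between ratio and update time.

**Theorem 1.** *Let $(\log\log n/\log n)^{1/3}\le\varepsilon\le1$. There is a randomized algorithm that maintains two initially empty strings $x,y$ of length at most $n$ under insertions, deletions and substitutions, in amortized time $n^{O(\varepsilon)}$ per update. After each update it reports a number $\widetilde L$. With high probability, throughout any polynomially long sequence of updates,*
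$$L(x,y)\big/2^{O(\sqrt{\varepsilon^{-1}\log n\log\log n})}\;\le\;\widetilde L\;\le\;L(x,y).$$
*This holds even if the updates depend on earlier answers.*

The theorem compares with earlier work as follows.

1. For the smallest $\varepsilon$, ratio and update time are both $2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}=n^{o(1)}$.
2. For every constant $\delta>0$, update time $O(n^\delta)$ suffices for ratio $2^{O(\sqrt{\log n\log\log n})}$.
3. Both ratios are smaller than that of the static algorithm in [Nos21].

The algorithm maintains a length and does not report a subsequence. Its proof also yields an index whose query time depends only subpolynomially on the text length.

**Corollary 2.** *A string $y$ of length $n$ can be preprocessed in time $\widetilde O(n)$ so that, given a string $x$ of length $m\le n$, we can compute an $n^{o(1)}$-approximation of $L(x,y)$ with high probability in time $m\cdot n^{o(1)}$.*

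## 2 Technical Overview

We regard the matching pairs, that is, the pairs $(a,b)$ with $x[a]=y[b]$, as points with row $a$ and column $b$. Common subsequences are increasing chains of points.

Our starting point is the central case distinction of Bringmann et al. [BCD21]. They cut the plane into blocks, which are covered by few diagonals. If many blocks have a long LCS, then so does some diagonal. Otherwise such blocks are scarce, and one can afford to examine a random set of blocks that hits a good solution. We turn this distinction into a step that can be repeated, and that can be paused while letters are deleted.

Fix a target length $K$ and a gap $\gamma=n^{o(1)}$. We ignore factors much smaller than $\gamma$ in this overview. Our *pruning* step splits a point set $P$ into two parts. The discarded part has no chain of length $K$ of a prescribed shape, and we try all shapes. The kept part is covered by about $|P|/K$ chains, which take the place of the diagonals.

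If $L<K/\gamma$, the kept part has at most about $|P|/\gamma$ points. So as long as it is larger, its size certifies that $L\ge K/\gamma$. We watch this size on a sample of a $1/K$ fraction of the rows, and we prune again only when it has dropped. After $O(\log_\gamma n)$ prunings nothing is left, and no long chain of the given shape exists. Thus an entire sequence of deletions causes very few prunings.

We cannot afford to store the point sets. We therefore sample rows along a tree, so that the outcome of a pruning in a few rows can be computed from its input in slightly more rows.

Even one row may contain too many points, since a letter of $x$ can occur $n$ times in $y$. We represent a row by the intervals of some width in which its letter occurs, and we reduce the width when few intervals remain. Pruning then only gives a cover by *weak* chains, which may use an interval repeatedly. Lemma 4 shows that such a cover is still a certificate when each row has many intervals.

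The result is a deletions-only algorithm whose total cost is $|x|\cdot n^{o(1)}$ plus $n^{o(1)}$ per deletion, *even if $y$ is much longer than $x$*. This asymmetric bound lets us add insertions by the logarithmic method of Bentley and Saxe [BS80].

**Comparison with Previous Approaches.** Lemma 4 generalizes the bound of $2nL$ on the number of matching pairs [BCD21, Lemma 7], which goes back to [BK18, HSSS19]. Its proof resembles Hirschberg's treatment of dominant matches [Hir77]. Greedy extraction of disjoint chains of boxes is due to Rubinstein, Seddighin, Song and Sun [RSSS19].

The closest static algorithm is that of Andoni et al. [ANSS22]. It combines greedy extraction with a recursion between dense and sparse instances, and with tree sampling in the spirit of [AKO10]. We use these ideas, but none of their theorems. Our new ingredients are a pruning step that treats all scales at once, its use as a certificate under deletions, and the interval representation of rows.

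Dyadic boxes also underlie [GJ21]. Our argument for adaptive adversaries is the standard one for algorithms whose output changes only once; compare [BJWY20].

**Organization of the Paper.** Section 3 fixes notation and parameters. Section 4 develops the tools, including pruning. Section 5 proves Theorem 1 and Corollary 2.

## 3 Preliminaries

We work on a word RAM, and a letter fits in a word. Logarithms are binary, and $\widetilde O$ hides factors polylogarithmic in $n$. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. We may assume that $n$ is a sufficiently large power of two. Intervals consist of integers. An interval $[kw,(k+1)w)$ is *aligned* of *width* $w$, and it is *dyadic* if $w$ is a power of two.

**String Notation.** Positions start at $0$. When only deletions occur, letters keep their original positions. A string is *preprocessed* if we store, for each letter, a balanced search tree of its undeleted positions. Preprocessing $y$ takes time $\widetilde O(|y|)$. Afterwards, deleting a position or finding the next occurrence of a letter takes time $\widetilde O(1)$.

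**Matching Pairs.** A *chain* is a set of points that increases strictly in both coordinates. A *matching pair* is a pair $(a,b)$ of undeleted positions with $x[a]=y[b]$. Thus $L=L(x,y)$ is the largest size of a chain of matching pairs.

**Parameters.** Fix an integer $h$ with $1\le h\le\log n/\log\log n$. Let $\lambda$ be the smallest power of two that is at least $8\log n$, and put
$$B=\lceil n^{1/h}\rceil,\qquad g=\lambda^{4h},\qquad\gamma=g^2,\qquad R=\Big\lceil\frac{3\log n}{\log g}\Big\rceil+6.$$
Then $R\le\lambda$ and $R=O(\log n/(h\log\log n))$.

**The Row Tree.** Consider the complete $B$-ary tree of depth $h$ whose leaves are the rows $0,\dots,B^h-1$. We identify a node with its interval of rows. The *ancestors* of a row are the nodes of depths $1,\dots,h$ that contain it. A node *meets* a point set if it contains the row of one of its points.

## 4 New Basic Tools

### 4.1 Branching Chains

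Let $u=(u_1,\dots,u_h)$ be a vector of positive reals. A nonempty chain is *$u$-branching* if, for every $j$, each node of depth $j-1$ that meets it has at least $u_j$ children that meet it. A *shape* is a vector $T=(T_1,\dots,T_h)$ of powers of two in $[1,B]$. There are at most $\lambda^h$ shapes.

**Lemma 3.**

1. *Every nonempty chain $Z$ contains a $T$-branching chain for some shape $T$ with $\prod_jT_j\ge|Z|/(2\lambda)^h$.*
2. *If a $T$-branching chain is colored with at most $c$ colors, then it contains a monochromatic $(T/c)$-branching chain.*

*Proof.* For the first part, let $N_h$ be the set of rows of $Z$. Given a set $N_j$ of nodes of depth $j$, classify their parents by the number of children in $N_j$, rounded down to a power of two. There are at most $\lambda$ classes. Let $N_{j-1}$ be the class with the most children in $N_j$ in total, and let $T_j$ be its power of two. Then $|N_j|\le2\lambda T_j|N_{j-1}|$. Since $|N_0|=1$, we get $|Z|\le(2\lambda)^h\prod_jT_j$. The points of $Z$ whose depth-$j$ ancestor lies in $N_j$ for every $j$ form a $T$-branching chain.

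For the second part, color the nodes that meet the chain from the bottom up. A leaf takes the color of its point, and any other node takes a most frequent color among its colored children. Keep the points whose ancestors all have the color of the root. ∎

### 4.2 Counting Segments

A *segment* is a pair $(a,J)$ of a row $a$ and an aligned interval $J$. Its width is $|J|$. It *contains* the matching pairs $(a,b)$ with $b\in J$, and it is *empty* if there are none. A *weak chain* is a sequence of segments of equal width in which $a$ increases strictly and $\min J$ does not decrease.

**Lemma 4.** *Let $E$ be a set of nonempty segments of equal width that occupies $s$ rows and is covered by $k$ weak chains. Then $|E|\le L\cdot(s+k)$.*

Taking width one, with the columns as weak chains, recovers the bound of $2nL$ on the number of matching pairs.

*Proof.* Write $(a,J)<(a',J')$ if $a<a'$ and $J$ lies strictly to the left of $J'$. For $e\in E$, let $\varphi(e)$ be the largest length of a $<$-increasing sequence in $E$ that ends in $e$. Choosing a matching pair from each segment of such a sequence gives a chain. Hence $1\le\varphi(e)\le L$.

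Call $e$ *leading* if it is the leftmost segment of $E$ in its row with value $\varphi(e)$. There are at most $sL$ leading segments.

If $e$ is not leading, its row has a segment $e^-$ to its left with $\varphi(e^-)=\varphi(e)$. Every $e'\in E$ that follows $e$ in a weak chain satisfies $e^-<e'$, and so $\varphi(e')>\varphi(e)$. Each weak chain therefore contains at most $L$ segments of $E$ that are not leading. ∎

### 4.3 Pruning Algorithm

Fix a shape $T$, and define
$$t_j=\lceil T_j/\lambda^4\rceil,\qquad K=t_1t_2\cdots t_h.$$
A *marking* marks each node of depth $j\ge1$ independently with probability $\min\{1,\lambda/t_j\}$. It defines a *sample* $S(I)\subseteq I$ for every node $I$. For a leaf, $S(I)=I$. Otherwise $S(I)$ is the union of the samples of the marked children of $I$. Note that $S(I)$ depends only on marks strictly below $I$. The sample $S$ of the root satisfies
$$\Pr[a\in S]\le\lambda^h/K\quad\text{for every row }a.\tag{1}$$

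**Lemma 5 (Pruning).** *Fix $P\subseteq[0,n)\times[0,n^2)$ with $|P|\le n^2$. A marking determines a set $\operatorname{Keep}(P)\subseteq P$ such that both of the following hold with probability at least $1-n^{-3}$.*

1. *$\operatorname{Keep}(P)$ is covered by at most $(2\lambda)^hX$ chains of at most $K$ points each, where $X$ is the number of points of $P$ with row in $S$.*
2. *$P\setminus\operatorname{Keep}(P)$ contains no $(T/\lambda^2)$-branching chain.*

*Proof.* A *box* is a product $Q=I\times J$ of a node $I$ and a dyadic interval $J\subseteq[0,n^2)$. It has the depth of $I$ and the width of $J$. Its *weight* is $X(Q)=|P\cap(S(I)\times J)|$. A box of positive weight has *type* $(w,\mu)$ if its width is $w$ and $\mu$ is the power of two with $\mu\le X(Q)<2\mu$. There are at most $\lambda$ widths and at most $\lambda^2$ types.

The *subboxes* of $Q$ are the boxes $I'\times J'$ where $I'$ is a child of $I$ and $J'\subseteq J$. A *box sequence* in $Q$ is a list of subboxes of one type whose nodes and intervals both increase strictly. The algorithm is as follows.

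1. *Packing.* For every box $Q$ of depth $j-1<h$ and every type, greedily select box sequences in $Q$ of length exactly $t_j$, using no subbox twice, until no further one exists. Ties are broken by the deterministic routine in the proof of Lemma 6. The subboxes used are *packed in $Q$*.
2. *Keeping.* For a box $Q$ of depth $h$, let $\operatorname{Keep}(Q)=P\cap Q$ if its width is one, and $\operatorname{Keep}(Q)=\emptyset$ otherwise. For any other box, let $\operatorname{Keep}(Q)$ be the union of $\operatorname{Keep}(Q')$ over all $Q'$ packed in $Q$.
3. *Output.* Let $\operatorname{Keep}(P)=\operatorname{Keep}(Q_0)$, where $Q_0=[0,B^h)\times[0,n^2)$.

**Hitting the Sequences:** We claim that, with probability at least $1-n^{-3}$, every selected sequence contains a box whose node is marked.

Fix $j$ and condition on all marks at depths greater than $j$. This determines the weights at depth $j$, and hence all sequences selected in boxes of depth $j-1$. At most $\lambda n^2$ boxes of depth $j$ have positive weight, and each is a subbox of at most $\lambda$ boxes. So there are at most $\lambda^2n^2$ such sequences. Each uses $t_j$ distinct nodes of depth $j$, which are all unmarked with probability at most $e^{-\lambda}$. The total failure probability is at most $h\lambda^2n^2e^{-\lambda}\le n^{-3}$. From now on assume that every selected sequence is hit.

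**The Kept Points:** We show by downward induction on $j$ that, for a box $Q$ of depth $j$, the set $\operatorname{Keep}(Q)$ is a union of at most $(2\lambda)^{h-j}X(Q)$ chains, each with at most $t_{j+1}\cdots t_h$ points. This is clear for $j=h$.

Let $Q$ have depth $j-1$, and consider a selected sequence of type $(w,\mu)$. The kept set of each of its boxes is a union of at most $2\mu(2\lambda)^{h-j}$ chains. Concatenate the first chains of all its boxes, then the second chains, and so on. This gives at most $2\mu(2\lambda)^{h-j}$ chains, each with at most $t_j\cdots t_h$ points.

Now fix $w$. From every selected sequence of width $w$, choose a box with a marked node. The chosen boxes are distinct and have equal depth and width, so they are disjoint. Every point counted in the weight of a chosen box is also counted in $X(Q)$. Hence the values $\mu$ of these sequences sum to at most $X(Q)$. Summing over the widths gives at most $2\lambda(2\lambda)^{h-j}X(Q)$ chains, which completes the induction. Since $X(Q_0)=X$, the first statement follows.

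**The Discarded Points:** Let $Z\subseteq P$ be a $(T/\lambda^2)$-branching chain. For a node $I$ that meets $Z$, let $J_I$ be the smallest dyadic interval containing the columns of the points of $Z$ with row in $I$.

Distinct nodes $I,I'$ of equal depth have $J_I\ne J_{I'}$. Indeed, the columns belonging to one node are all smaller than those belonging to the other. This excludes a common interval of width one. It also excludes a wider common interval, because by minimality both nodes would have columns in both of its halves. Consequently, if $J_I$ and $J_{I'}$ have equal width, then they are disjoint and ordered like $I$ and $I'$.

We show from the bottom up that $I\times J_I$ has positive weight and keeps a point of $Z$. For an internal node $I$, we show this for every box $Q=I\times J$ with $J\supseteq J_I$. The claim for leaves is immediate.

Let $I$ have depth $j-1$. At least $T_j/\lambda^2$ of its children $I'$ meet $Z$, and their boxes $I'\times J_{I'}$ are subboxes of $Q$ of positive weight. At least $\lceil T_j/\lambda^4\rceil=t_j$ of these boxes have the same type. By the ordering just shown, they form a box sequence. Since the greedy selection is maximal, one of them is packed in $Q$, and so $Q$ keeps a point of $Z$. In particular, some sequence was selected in $Q$. It contains a box of positive weight with a marked node, so $X(Q)>0$.

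Taking $Q=Q_0$ shows that $Z$ intersects $\operatorname{Keep}(P)$. ∎

We never run this algorithm on all of $P$. The next lemma computes only the part of its output that we need.

**Lemma 6 (Local Pruning).** *Let $A\subseteq A^+$ be sets of rows such that $S(I')\subseteq A^+$ for every child $I'$ of a node that intersects $A$. Given access to the marking and the $N$ points of $P$ with row in $A^+$, we can compute the points of $\operatorname{Keep}(P)$ with row in $A$ in time $\widetilde O(B^2(N+1))$.*

*Proof.* Call a node *relevant* if it contains a row of $A$ that holds a point. The weights of all boxes at children of relevant nodes depend only on the given points. Each point lies in $\widetilde O(1)$ boxes, and each box is a subbox of at most $\lambda$ boxes. So in time $\widetilde O(N)$ we can list, for all boxes at relevant nodes, their subboxes of positive weight. For each such box we store these subboxes in search trees, one for each type and child.

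For a fixed box and type, we find a box sequence by dynamic programming. For $i,k\le B$, compute the leftmost interval in which a sequence of $k$ unused subboxes from the first $i$ children can end. Entry $(i,k)$ follows from entries $(i-1,k)$ and $(i-1,k-1)$ by one successor query, and we prefer entry $(i-1,k)$ in case of a tie. Since $t_j\le B$, a search takes time $\widetilde O(B^2)$. Every search except the last removes a subbox from the list. All packings at relevant nodes therefore take time $\widetilde O(B^2N)$.

Finally, for each point with row in $A$, go through the boxes containing it from the bottom up and determine which of them keep it. All these boxes are at relevant nodes, and this takes time $\widetilde O(1)$ per point. ∎

## 5 Main Algorithm

We first state a version of the main result for deletions only, and derive Theorem 1 from it. Sections 5.1 and 5.2 then prove this version.

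**Theorem 7 (Deletions Only).** *We are given a string $x$ of length $1\le m\le n$ and a preprocessed string $y$ with positions in $[0,n)$, some of which may already be deleted. Under adaptive deletions from both strings, we can maintain a number $\widetilde L$ such that w.h.p. $L/\lambda^{14h}\le\widetilde L\le L$ at all times. Initialization and $d$ deletions take total time $(m+d)\Delta$, where $\Delta=\lambda^{O(h)}B^{R+2}$.*

The algorithm only queries the search trees of $y$, so several instances can share them.

*Proof of Theorem 1 and Corollary 2 assuming Theorem 7.* Treat a substitution as a deletion followed by an insertion. Store each string in a balanced tree, so that we can convert between a stored letter and its current position in time $O(\log n)$.

We partition $x$ into subsequences $x_0,\dots,x_{\log n}$, called *pieces*. At the $u$-th insertion into $x$, let $k\le\log n$ be maximal such that $2^k$ divides $u$. Merge the new letter and the undeleted letters of $x_0,\dots,x_k$, in their order in $x$, into a new piece $x_k$. Preprocess it, and empty the pieces of smaller index.

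The new piece has at most $2^k$ letters. This is trivial for $k=\log n$. For smaller $k$, it holds because $x_0,\dots,x_k$ were empty after insertion $u-2^k$. We partition $y$ in the same way.

We run one instance of Theorem 7 for every pair of pieces $(x_k,y_{k'})$, and use the estimate $0$ if one of them is empty. When a piece is created, we discard the instances of the pieces it replaces. We then start new instances against all pieces of the other string, with fresh randomness. *The new piece always plays the role of $x$ in Theorem 7.* A deletion is passed to the $O(\log n)$ instances that contain the letter. We report the largest estimate of any instance.

**Approximation Guarantee:** Pieces are subsequences, and every matching pair belongs to one pair of pieces. Hence
$$\max_{k,k'}L(x_k,y_{k'})\le L(x,y)\le(\log n+1)^2\max_{k,k'}L(x_k,y_{k'}).$$
By a union bound over all instances, w.h.p. the reported value never exceeds $L(x,y)$ and is always within a factor $\lambda^{O(h)}$ of it.

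**Running Time:** Creating a piece of index $k$ accounts for total time $\widetilde O(2^k\Delta)$. This happens at most $u/2^k$ times during the first $u$ insertions into a string. A deletion accounts for time $\widetilde O(\Delta)$. So the amortized update time is $\widetilde O(\Delta)$.

Choose $h=\lceil\sqrt{\log n/(\varepsilon\log\log n)}\,\rceil$, which is at most $\log n/\log\log n$. Since $\varepsilon^3\ge\log\log n/\log n$, we have
$$\lambda^{O(h)}=2^{O(\sqrt{\varepsilon^{-1}\log n\log\log n})}\le n^{O(\varepsilon)}.$$
Moreover, $B\le n^{2/h}$ and $R/h=O(\varepsilon)$, so $B^{R+2}=n^{O(\varepsilon)}$. This proves Theorem 1. Corollary 2 is Theorem 7 with $d=0$ and the value of $h$ given by the smallest $\varepsilon$. ∎

### 5.1 Testing a Single Shape

Fix a shape $T$, let $t_j$ and $K$ be as in Section 4.3, and put $H=\lceil K/\gamma\rceil$. A *tester* processes deletions and may at some point *stop*. It produces no other output. It is *correct* if the following hold after initialization and after every deletion:

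- **(a)** If it has not stopped, then $L\ge H$.
- **(b)** If it has stopped, then there is no $T$-branching chain of matching pairs.

**Theorem 8 (Tester).** *In the setting of Theorem 7, there is a tester that is correct with probability at least $2/3$ on every fixed sequence of deletions. Initialization and $d$ deletions always take total time $m\lambda^{O(h)}B^{R+2}+\widetilde O(d)$.*

*Proof.* We first describe and analyze a process on all rows of $x$. In the running time analysis we show how to simulate it on few rows.

The process holds a set of segments. Their widths are powers of $\gamma$, and all segments in one row have the same width. Let $\Psi$ be the sum of the squared widths of all current segments. Draw $R$ independent markings, with root samples $S_1,\dots,S_R$. Let $\Psi_i$ be the part of $\Psi$ that comes from rows in $S_i$.

To apply Lemma 5, we encode nonempty segments as points of $[0,n)\times[0,n^2)$. A segment $(a,\{b\})$ of width one becomes $(a,b)$. A wider segment $(a,J)$ becomes $(a,\,n\cdot\min J+a)$. For width one, chains of encoded points are chains of matching pairs. For any fixed larger width, they are exactly the weak chains.

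1. *Initialization.* Let $W$ be the smallest power of $\gamma$ with $W\ge n$. Give every position $a$ of $x$ the segment $(a,[0,W))$.
2. *Cleanup.* This step runs after initialization, after each deletion and after each pruning. Remove all empty segments. While some row has width $w>1$ and between $1$ and $2H-1$ segments, *split* it: replace each of its segments by its nonempty subsegments of width $w/\gamma$.
3. *Phases.* For $i=1,\dots,R$:
   - Process deletions as long as $\Psi_i\ge g^{R-i}$.
   - Once $\Psi_i<g^{R-i}$, *prune*: separately for each width, apply Lemma 5 with the $i$-th marking to the encoded segments of that width, and discard those that are not kept.
4. Stop.

We measure time by the number of deletions so far. Several phases may end at the same time. By extending the sequence, we may assume that it eventually deletes every letter. There are at most $2n+1$ times and at most $\lambda$ widths.

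Call a pruning *successful* if both conclusions of Lemma 5 hold for every width. Condition on the first $i-1$ markings. This fixes the start of phase $i$, and it fixes the segments that this phase would hold at each later time if it had not yet ended. So we can apply Lemma 5 to each pair of a time and a width. By a union bound, the probability that some pruning is unsuccessful is at most
$$R(2n+1)\lambda n^{-3}=o(1).\tag{2}$$

**Approximation Guarantee:** We show that (b) holds if all prunings are successful. When phase $R$ ends we have $\Psi_R<1$, so no row of $S_R$ holds a segment. By the first part of Lemma 5, the last pruning discards all segments.

Cleanup never loses a matching pair that still exists. So every matching pair that exists when the process stops was contained in a segment discarded by some pruning. Color the pair by the phase of that pruning and the width of that segment. This uses at most $R\lambda\le\lambda^2$ colors.

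Suppose there is a $T$-branching chain of matching pairs. By Lemma 3 it has a monochromatic $(T/\lambda^2)$-branching subchain. The discarded segments containing these pairs have equal width and lie in the same rows as the pairs. Their encodings therefore form a $(T/\lambda^2)$-branching chain that was entirely discarded in one application of Lemma 5. This contradicts the second part of that lemma. Later deletions create no new chains, so (b) holds.

**Upper Bound:** Let $\tau$ be the first time at which $L<H$. Since $L$ is an integer, $L<K/\gamma$ at time $\tau$. To prove (a), we show that all phases are likely to end by time $\tau$. Phase 1 ends at time $0$, because
$$\Psi_1\le nW^2\le n^3g^4<g^{R-1}.$$

**Claim 9.** *Suppose that phase $i$ ends by time $\tau$ with a successful pruning. Continue the process until time $\tau$, with cleanup but without further pruning. Then at time $\tau$,*
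$$\Psi\le3(2\lambda)^h\cdot\frac K\gamma\cdot g^{R-i}.$$

*Proof.* Let $X_w$ be the number of segments of width $w$ in rows of $S_i$ just before the pruning. Then $\sum_wX_ww^2<g^{R-i}$. The encodings of the kept segments of width $w$ are covered by at most $k_w=(2\lambda)^hX_w$ chains of at most $K$ points each. Consider the rows that had width $w$ at the pruning.

First take the rows that have been split since. They come from at most $k_wK$ kept segments. Each of these has been replaced by disjoint segments of width at most $w/\gamma$, whose squared widths sum to at most $w^2/\gamma$. So these rows contribute at most $k_wKw^2/\gamma$ to $\Psi$.

Now let $E$ be the set of segments at time $\tau$ in the rows that have not been split. These segments are nonempty and were kept by the pruning. If $w=1$, each covering chain has at most $L$ surviving points, so $|E|\le Lk_w$. If $w>1$, cleanup ensures that every row occupied by $E$ has at least $2H$ segments. Lemma 4 and $L<H$ then give
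$$|E|\le L\Big(\frac{|E|}{2H}+k_w\Big)\le\frac{|E|}2+Lk_w.$$
In both cases $|E|\le2Lk_w\le2k_wK/\gamma$.

Together, the two kinds of rows contribute at most $3k_ww^2K/\gamma$. Summing over $w$ proves the claim. ∎

Let $i<R$, and condition on any outcome of the first $i$ markings that satisfies the hypothesis of Claim 9. The segments considered in the claim are then fixed, and $S_{i+1}$ is independent of them. If phase $i+1$ does not end by time $\tau$, these segments satisfy $\Psi_{i+1}\ge g^{R-i-1}$. By (1) and Markov's inequality, this has probability at most
$$\frac{\lambda^h}{K}\cdot\frac{3(2\lambda)^hKg^{R-i}}{\gamma\,g^{R-i-1}}=\frac{3(2\lambda^2)^h}{g}\le\frac6{\lambda^2}.$$
Summing over the phases and adding (2), the process is correct with probability at least $1-6/\lambda-o(1)$.

**Running Time:** Call a node *lucky* if at least one of the $R$ markings marks it. Let $A_i$ be the set of rows with at most $R-i$ unlucky ancestors. Then $A_1\supseteq\dots\supseteq A_R$, and $A_R$ contains every $S_i$.

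During phase $i$ we store only the segments in rows of $A_i$. Cleanup treats each row separately, so we can maintain these segments and the value $\Psi_i$ exactly.

At the end of a phase $i<R$, we apply Lemma 6 with $A=A_{i+1}$ and $A^+=A_i$. To check its hypothesis, let $I'$ be a child of a node that intersects $A_{i+1}$. Take a row in the sample of $I'$ under the $i$-th marking. This row has at most $R-i-1$ unlucky ancestors above $I'$ and none below $I'$. So it lies in $A_i$, even if $I'$ is unlucky. At the end of phase $R$ we simply stop. The simulation thus stops at the same time as the full process.

We next bound the number of stored rows. Nodes are lucky independently, and a node of depth $j$ is lucky with probability at most $R\lambda/t_j\le\lambda^2/t_j$. Take a union bound over the set $F$ of depths of unlucky ancestors, and use $t_j\le B$. This gives
$$\Pr[a\in A_1]\le\sum_{\substack{F\subseteq\{1,\dots,h\}\\|F|<R}}\;\prod_{j\notin F}\frac{\lambda^2}{t_j}\le\frac{(2\lambda^2)^hB^R}{K}=:p.$$
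Only nodes that contain a position of $x$ need marks. Drawing these marks and finding the positions in each $A_i$ takes time $\widetilde O(m)$. If $A_1$ contains more than $10pm$ positions of $x$, we give up and stop at once. This has probability at most $1/10$, so the tester is still correct with probability at least $2/3$.

A row is split fewer than $\lambda$ times, and each split creates fewer than $2H\gamma\le4K\gamma$ segments. The number of segments ever stored is therefore at most
$$N=10pm\cdot4\lambda K\gamma=m\lambda^{O(h)}B^R.$$
Splits use successor queries in $y$ and cost $\widetilde O(1)$ per created segment. All prunings together cost $\widetilde O(B^2N)$ by Lemma 6.

It remains to detect empty segments. A deletion in $x$ removes the segments of one row. For deletions in $y$, we keep each stored segment $(a,J)$ in a search tree under the key $(x[a],J)$. Suppose that a letter $\sigma$ is deleted from position $b$ of $y$. For each width, we test whether $\sigma$ still occurs in the aligned interval $J$ that contains $b$. If it does not, we remove all segments with key $(\sigma,J)$, and afterwards we clean up their rows. Apart from splits, this costs $\widetilde O(1)$ per deletion and per removed segment.

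The total time is $\widetilde O(m+B^2N+d)$, as claimed. ∎

### 5.2 Combining the Testers

*Proof of Theorem 7.* For every shape $T$, run $\Theta(\log n)$ independent copies of the tester of Theorem 8. Combine them into one tester that stops as soon as more than half of the copies have stopped. Let $H(T)$ denote its threshold. We report
$$\widetilde L=\max\{H(T):\text{the combined tester for }T\text{ has not stopped}\},$$
where the maximum of the empty set is $0$.

**Success Probability:** Fix a sequence of deletions. By the Chernoff bound, w.h.p. more than half of the copies are correct. In that case, while the combined tester runs some correct copy runs, and once it has stopped some correct copy has stopped. So the combined tester is correct.

Now let the updates be adaptive, and consider one combined tester. Fix all other random choices, including those of the adversary and of all other instances. Consider the hypothetical execution in which this tester never announces a stop. Its input strings and its sequence of deletions in that execution do not depend on its own random choices. So w.h.p. it is correct on that sequence.

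The real execution agrees with the hypothetical one until the tester stops. From then on, (a) is vacuous and (b) is preserved by arbitrary deletions. Hence the tester is w.h.p. correct in the real execution. There are at most $\lambda^h=n^{O(1)}$ shapes, so w.h.p. all combined testers are correct.

**Upper Bound:** Property (a) gives $\widetilde L\le L$.

**Approximation Guarantee:** Suppose that $L\ge1$. By Lemma 3, there is a $T$-branching chain of matching pairs for a shape $T$ with $\prod_jT_j\ge L/(2\lambda)^h$. By (b), the tester for $T$ has not stopped. Hence
$$\widetilde L\ge\frac K\gamma\ge\frac{\prod_jT_j}{\lambda^{4h}\cdot\lambda^{8h}}\ge\frac L{\lambda^{14h}}.$$

**Running Time:** We run $O(\lambda^h\log n)$ copies of the tester of Theorem 8, and we recompute the maximum after each deletion. The total time is $(m+d)\lambda^{O(h)}B^{R+2}$. This proves Theorem 7, and with it Theorem 1 and Corollary 2. ∎
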